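\documentclass[a4paper,11pt]{article}
\usepackage{fullpage,mathtools,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{lemma}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{Prop}[Th]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Th]{Definition}
\newtheorem{Pro}[Th]{Problem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hh}{\mathbb{H}}
\newcommand{\1}{\boldsymbol{1}}
\newcommand{\Mcal}{\mathcal{M}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Diag}{\operatorname{Diag}}
\newcommand{\m}{\mathrm{maxroot}}
\newcommand{\ab}{\mathrm{Ab}}
\newcommand{\ovl}{\overline}
\newcommand{\cd}{c_{\mathrm{diag}}}
\newcommand{\cn}{c_{\mathrm{nor}}}
\newcommand{\HS}{\mathrm{HS}}
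\newcommand{\bl}{\mathrm{bl}}

\title{\textbf{Transversal Paving of Real Stable Polynomials and Commutators with a Normal Factor}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Every $n\times n$ complex matrix $A$ of trace zero is a commutator $BC-CB$. Johnson, Ozawa and Schechtman asked how small $\|B\|\|C\|$ can be made, and obtained $O_\varepsilon(n^\varepsilon)\|A\|$ with a normal $B$, which is diagonal when $A$ has zero diagonal. Shen, Wang and Zhi recently removed the dependence on $n$ for unrestricted $B$. We determine the correct order in both structured forms of the problem. With $B$ normal, the bound is independent of $n$. With $B$ diagonal, it is of order $\sqrt{\log n}$. The previous upper bound in both cases was $\exp(O(\sqrt{\log n}))$.

Both results rest on a paving theorem for multi-affine real stable polynomials whose variables are divided into blocks. We will show that one variable can be selected from each block so that the restriction of the polynomial to the selected variables has a small largest root. The bound is sensitive to the second-order coefficients. It yields an extension of Anderson's paving theorem in which the pattern of diagonal blocks is replaced by an arbitrary kernel.
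\end{abstract}

\section{Introduction}

In 1936, Kenjiro Shoda \cite{Sho} proved that a complex square matrix has trace zero if and only if it is a commutator $[B,C]=BC-CB$. The usual proof has two steps. First, one passes to an orthonormal basis in which the matrix $A$ has zero diagonal. Then one takes $B=\Diag(b_1,\dots,b_n)$ with distinct entries, and sets $C_{ij}=A_{ij}/(b_i-b_j)$ for $i\ne j$. The factor $B$ is therefore normal, and it is diagonal if $A$ had zero diagonal to begin with.

In 2013, Johnson, Ozawa and Schechtman \cite{JOS} asked for the best bound on $\|B\|\|C\|$ in terms of $\|A\|$, where $\|\cdot\|$ is the operator norm. Two constants arise from their work. Let $\cn(n)$ be the least $c$ such that every $A\in\Mcal_n(\C)$ of trace zero equals $[B,C]$ with $B$ normal and $\|B\|\|C\|\le c\|A\|$. Let $\cd(n)$ be the least $c$ such that every $A\in\Mcal_n(\C)$ with zero diagonal has such a representation with $B$ diagonal. The first step above shows that $\cn(n)\le\cd(n)$.

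\begin{Pro}\label{Pro:Main}
Is $\cn(n)$ bounded? What is the order of growth of $\cd(n)$?
\end{Pro}

It is shown in \cite{JOS} that both constants are $O_\varepsilon(n^\varepsilon)$ for every $\varepsilon>0$. The argument paves $A$ recursively and loses a constant factor at each level. After Marcus, Spielman and Srivastava \cite{MSS2} solved the Kadison-Singer problem, Ravichandran and Srivastava \cite{RS} found pavings of optimal size, and with them the recursion gives $\exp(O(\sqrt{\log n}))$. Angel and Schechtman \cite{AS} treated the variant in which $A$ and $C$ are measured in the Hilbert-Schmidt norm, where the answer is of order $\sqrt{\log n}$.

Recently, Shen, Wang and Zhi \cite{SWZ} proved a bound independent of $n$ when no condition is placed on $B$. They also showed that $\cd(n)$ grows at least like $\sqrt{\log n}$. To our knowledge, the estimate of \cite{RS} has remained the best upper bound for both $\cn(n)$ and $\cd(n)$. The next two theorems solve Problem~\ref{Pro:Main}. All logarithms are natural.

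\begin{Th}\label{Th:Normal}
There is an absolute constant $K$ such that every $A\in\Mcal_n(\C)$ of trace zero can be written as $A=[B,C]$ with $B$ normal and $\|B\|\|C\|\le K\|A\|$.
\end{Th}

\begin{Th}\label{Th:Diagonal}
For every $n\ge2$,
\[
\tfrac1{14}\sqrt{\log n}\ \le\ \cd(n)\ \le\ 60\sqrt{9+\log n}.
\]
\end{Th}

Theorem~\ref{Th:Normal} implies the dimension-free bound of \cite{SWZ}, and our proof does not use that paper. In Theorem~\ref{Th:Diagonal} the new part is the upper bound. We include a short proof of the lower bound for completeness.

Our approach follows Alishahi and Barzegar \cite{AB}. Extending the work of Leake and Ravichandran \cite{LR}, they showed that paving is a property of multi-affine real stable polynomials, with partial derivatives in the role of principal submatrices. One may then pave polynomials that are not given as the characteristic polynomial of a matrix. They did this for the kernel polynomials of strongly Rayleigh processes. We will do it for a convolution of several characteristic polynomials, and we will need a paving theorem of a different shape.

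To state it, we introduce some notation. A real polynomial is \textit{real stable} if it does not vanish when all its variables lie in the open upper half-plane $\Hh$. Let $V$ be a finite set. For $S\subseteq V$, put $z^S=\prod_{v\in S}z_v$ and $\partial^S=\prod_{v\in S}\partial_v$. We write a multi-affine polynomial in the variables $(z_v)_{v\in V}$ as
\[
g(z)=\sum_{S\subseteq V}a_S(g)\,z^{V\setminus S}.
\]
We call $g$ \textit{monic stable} if it is real stable and $a_\emptyset(g)=1$, and \textit{centered} if $a_{\{v\}}(g)=0$ for all $v$. Its \textit{restriction} to $S$ is $g_S=\partial^{V\setminus S}g$, and its \textit{diagonalization} is $\ovl g(x)=g(x,\dots,x)$. For centered $g$ we set
\[
\sigma_v^2(g)=-\sum_{w\ne v}a_{\{v,w\}}(g).
\]
The basic example is $\chi[H](z)=\det(\Diag(z)-H)$, where $H$ is Hermitian with zero diagonal. This polynomial is monic stable and centered. Its restriction to $S$ is $\chi[H_S]$, where $H_S$ is the principal submatrix on $S$, and $\sigma_v^2(\chi[H])=\sum_w|H_{vw}|^2$.

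A \textit{transversal} of a partition $V=V_1\sqcup\dots\sqcup V_n$ is a set that contains exactly one element of each block $V_i$.

\begin{Th}\label{Th:Transversal}
Let $V=V_1\sqcup\dots\sqcup V_n$ with $|V_i|=r\ge1$, and let $\Lambda,s>0$. Let $g$ be a centered monic stable polynomial on $V$. Suppose that the roots of $\ovl g$ lie in $[-\Lambda,\Lambda]$ and that $\sum_{v\in V_i}\sigma_v^2(g)\le s^2$ for every $i$. Then there is a transversal $T$ such that
\[
\m(\ovl{g_T})\le\frac{2(\Lambda+s)}{r}.
\]
\end{Th}

For $g=\chi[H]$ with $\|H\|\le1$, one can always take $s=\sqrt r$. This gives the rate $r^{-1/2}$ known from the selector forms of the Kadison-Singer theorem (see \cite{BL}). When $s$ is comparable to $\Lambda$, the rate improves to $1/r$. The following consequence depends on this improvement.

\begin{Th}\label{Th:Kernel}
Let $A\in\Mcal_n(\C)$ have zero diagonal, let $\Omega$ be a set of size $r$, and let $W_1,\dots,W_m$ be complex matrices indexed by $\Omega$. There are $\omega_1,\dots,\omega_n\in\Omega$ such that
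\[
\forall l\in[m]\ :\ \Big\|\big(A_{ij}\,W_l(\omega_i,\omega_j)\big)_{i,j\in[n]}\Big\|\le14(2m+1)\,\frac{\|W_l\|_{\HS}}{r}\,\|A\|.
\]
If $r\ge49(2m+1)^2n$, then the $\omega_i$ can be chosen to be distinct.
\end{Th}

For $m=1$ and $W_1=I$, this is Anderson's paving statement with the optimal rate $r^{-1/2}$ of \cite{RS}. We will apply it to the kernel $1/(\omega-\omega')$ on a planar grid. All scales are then handled at once, so the losses of the recursion do not occur. The idea of drawing the entries of $B$ at random from a grid is due to Angel and Schechtman \cite{AS}; Theorem~\ref{Th:Kernel} supplies an outcome that is good in the operator norm.

We will prove Theorems~\ref{Th:Transversal} and~\ref{Th:Kernel} in Section~\ref{Sec:Paving}, and Theorem~\ref{Th:Diagonal} in Subsection~\ref{Subsec:Diagonal}. There we will also show that every bounded operator on $\ell^2(\N)$ with zero diagonal is a sum of two commutators with diagonal operators. In Subsection~\ref{Subsec:Normal} we will combine transversals with changes of basis to prove Theorem~\ref{Th:Normal}.

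\section{Preliminaries}

We write $[n]=\{1,\dots,n\}$ and $\1=(1,\dots,1)$. Inequalities between vectors are coordinatewise. The largest root of a real rooted polynomial $p$ is $\m(p)$, which is $-\infty$ for a nonzero constant. For a matrix $A$, we put $\re A=(A+A^*)/2$ and $\im A=(A-A^*)/(2\mathrm i)$, and $\|A\|_{\HS}$ is its Hilbert-Schmidt norm.

\subsection{Interlacing Families}

We need only one step of the method of interlacing families. It is the combination of \cite[Theorem 2.1]{Ded} and \cite[Lemma 4.2]{MSS1}.

\begin{Prop}\label{Prop:Interlacing}
Let $f_1,\dots,f_r$ be monic polynomials of equal degree, and suppose that every convex combination of them is real rooted. Then $\m(f_k)\le\m(f_1+\dots+f_r)$ for some $k$.
\end{Prop}

\subsection{Stable Polynomials}

The following facts can be found in \cite{BB10}. The third is a special case of Theorem 1.3 there.

\begin{Prop}\label{Prop:Closure}
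\begin{enumerate}
\item If $H$ is Hermitian, then $\chi[H]$ is real stable.
\item Real stability is preserved by products, by identifying variables, and by multiplying variables by positive numbers.
\item If $p$ and $q$ are real stable and $q$ is homogeneous, then $q(\partial)p$ is real stable or zero.
\end{enumerate}
\end{Prop}

\begin{Def}
Let $p$ be real stable in $n$ variables. Its \textit{barrier functions} are $\Phi_p^i=\partial_ip/p$. We write $u\in\ab_p$, and say that $u\in\R^n$ is \textit{above the roots} of $p$, if $p(x)\ne0$ for all $x\ge u$.
\end{Def}

We will use a classical fact: a real rational function whose imaginary part is non-positive on $\Hh$ has the form
\begin{equation}\label{Eq:Pick}
\alpha-\beta t+\sum_k\frac{w_k}{t-\lambda_k},\qquad \alpha,\lambda_k\in\R,\quad\beta,w_k\ge0.
\end{equation}
The next lemma is standard in the barrier method (compare \cite[Section 5]{MSS2}).

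\begin{lemma}\label{Lem:Pick}
Let $p$ be real stable in $n$ variables and let $u\in\R^n$.
\begin{enumerate}
\item Let $e\ge0$, and suppose that $t\mapsto p(u+te)$ is not identically zero. Then this polynomial is real rooted, and $\Phi_p^i(u+te)$ has the form \eqref{Eq:Pick}, where the $\lambda_k$ are its roots. In particular, $\Phi_p^i(u+te)$ is non-increasing on every interval free of these roots.
\item If $u\in\ab_p$ and $\partial_ip\not\equiv0$, then $u\in\ab_{\partial_ip}$.
\end{enumerate}
\end{lemma}

\begin{proof}
At a point of $\Hh^n$, the roots of $p$ in the $i$-th variable lie outside $\Hh$, so $\im\Phi_p^i\le0$. For $t\in\Hh$, the point $u+te$ is the limit of $u+te+\mathrm i\varepsilon\1\in\Hh^n$ as $\varepsilon\downarrow0$. Hurwitz's theorem gives $p(u+te)\neq0$, and continuity gives $\im\Phi^i_p(u+te)\le0$. This proves part 1.

For part 2, let $x\ge u$. The roots of $p$ in the $i$-th variable at $x$ are real and smaller than $x_i$, so $\Phi_p^i(x)\ge0$. By part 1, $\Phi_p^i$ is non-increasing in each coordinate above $u$. If it vanished at $x$, it would vanish on the whole orthant above $x$, and then $\partial_ip\equiv0$.
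\end{proof}

Restrictions of monic stable polynomials are monic stable, by Proposition~\ref{Prop:Closure}. They share several properties with principal submatrices.

\begin{lemma}\label{Lem:Monic}
Let $g$ be monic stable on $V$ and let $v\in V$.
\begin{enumerate}
\item There is a probability measure $\mu_v$ on the roots of $\ovl g$ such that
\[
\frac{\ovl{\partial_vg}(x)}{\ovl g(x)}=\int\frac{d\mu_v(y)}{x-y}.
\]
If $g$ is centered, then $\mu_v$ has mean $0$ and second moment $\sigma_v^2(g)$.
\item An interval that contains the roots of $\ovl g$ contains the roots of every $\ovl{g_S}$. Moreover, $b\1\in\ab_g$ whenever $b>\m(\ovl g)$.
\item If $a_{\{v\}}(g)=0$, then $\ovl g(x)\le x\,\ovl{\partial_vg}(x)$ for all $x>\m(\ovl{\partial_vg})$.
\end{enumerate}
\end{lemma}

\begin{proof}
The quotient in part 1 is $\Phi_g^v(x\1)$, so it has the form \eqref{Eq:Pick}. It is asymptotic to $1/x$ at infinity, which forces $\alpha=\beta=0$ and $\sum_kw_k=1$. Suppose that $g$ is centered, and put $N=|V|$ and $c=\sum_{|S|=2}a_S(g)$. Then
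\[
\ovl g(x)=x^N+cx^{N-2}+\cdots,\qquad\ovl{\partial_vg}(x)=x^{N-1}+\big(c+\sigma_v^2(g)\big)x^{N-3}+\cdots.
\]
The quotient is thus $x^{-1}+\sigma_v^2(g)x^{-3}+O(x^{-4})$, which gives the two moments.

By part 1, $\ovl{\partial_vg}$ has no zeros outside an interval that contains the roots of $\ovl g$. Iterating gives the first claim of part 2. The second claim follows because all coefficients of $g(b\1+z)=\sum_S\ovl{g_S}(b)z^{V\setminus S}$ are positive.

For part 3, note that $-\ovl g/\ovl{\partial_vg}=-1/\Phi_g^v(x\1)$ also has non-positive imaginary part on $\Hh$. At infinity it equals $-x-a_{\{v\}}(g)+O(1/x)$. By \eqref{Eq:Pick}, $\ovl g(x)/\ovl{\partial_vg}(x)=x-\sum_kw_k/(x-\lambda_k)$, where $w_k\ge0$ and the $\lambda_k$ are roots of $\ovl{\partial_vg}$. The claim follows.
\end{proof}

\subsection{Convolution}

For multi-affine polynomials $g$ and $h$ on $V$, define $g\boxplus h$ by
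\[
a_S(g\boxplus h)=\sum_{R\subseteq S}a_R(g)\,a_{S\setminus R}(h).
\]
This operation is bilinear, commutative and associative, its unit is $z^V$, and $(g\boxplus h)_S=g_S\boxplus h_S$. For characteristic polynomials it is, up to scaling, the mixed determinant used in \cite{BB08,LR,RS}. In that case, part 2 below is due to Ravichandran and Srivastava \cite{RS}, and we follow them in removing one index at a time.

\begin{Prop}\label{Prop:Convolution}
Let $g$ and $h$ be monic stable on $V$, and let $f=g\boxplus h$. Then $f$ is monic stable, and the following hold.
\begin{enumerate}
\item If the roots of $\ovl g$ lie in $[-\Lambda_1,\Lambda_1]$ and those of $\ovl h$ lie in $[-\Lambda_2,\Lambda_2]$, then the roots of $\ovl f$ have absolute value at most $\Lambda_1+\Lambda_2$.
\item If $h$ is centered, then $\m(\ovl g)\le\m(\ovl f)$.
\item If $g$ and $h$ are centered, then so is $f$, and $\sigma_v^2(f)=\sigma_v^2(g)+\sigma_v^2(h)$.
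\end{enumerate}
\end{Prop}

\begin{proof}
We have
\begin{equation}\label{Eq:Convolution}
f(x+y)=\prod_{v\in V}(\partial_{x_v}+\partial_{y_v})\,g(x)h(y)=\sum_{S\subseteq V}g_S(x)\,h_{V\setminus S}(y).
\end{equation}
Indeed, by bilinearity it is enough to check this for monomials, one variable at a time, where it reads $z\boxplus z=z$, $z\boxplus1=1$ and $1\boxplus1=0$. Setting $x=y=z/2$ shows that $f$ is real stable. Next take $x=a\1$ and $y=b\1$ with $a>\Lambda_1$ and $b>\Lambda_2$. By Lemma~\ref{Lem:Monic}, all terms on the right of \eqref{Eq:Convolution} are positive. If instead $a<-\Lambda_1$ and $b<-\Lambda_2$, they all have sign $(-1)^{|V|}$. This proves part 1. Part 3 is immediate from the definition.

For part 2, fix $v\in V$ and write $g=z_vg_1+g_0$ and $h=z_vh_1+h_0$, where $g_0,g_1,h_0,h_1$ are polynomials on $V\setminus\{v\}$. Consider the three monic stable polynomials
\begin{align*}
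f&=z_v(g_1\boxplus h_1)+g_0\boxplus h_1+g_1\boxplus h_0,\\
F:=g\boxplus(z_vh_1)&=z_v(g_1\boxplus h_1)+g_0\boxplus h_1,\\
G:=(z_vg_1)\boxplus h&=z_v(g_1\boxplus h_1)+g_1\boxplus h_0,
\end{align*}
where the convolutions on the right are taken on $V\setminus\{v\}$. We have $f-F=G-z_v\partial_vG$, $\partial_vG=\partial_vf$ and $a_{\{v\}}(G)=0$. Let $x>\m(\ovl f)$. Then $x>\m(\ovl{\partial_vG})$ by part 2 of Lemma~\ref{Lem:Monic}, so part 3 of that lemma gives $\ovl F(x)\ge\ovl f(x)>0$. Hence $\m(\ovl F)\le\m(\ovl f)$.

In other words, replacing $h$ by the centered monic stable polynomial $z_v\partial_vh$ does not increase the largest root of the convolution. Doing this for every $v$ turns $h$ into $z^V$ and the convolution into $g$.
\end{proof}

\section{Transversal Paving for Real Stable Polynomials}\label{Sec:Paving}

We will prove Theorem~\ref{Th:Transversal} in Subsection~\ref{Subsec:Polynomials}. In Subsection~\ref{Subsec:Matrices} we will derive a version for several matrices, and from it Theorem~\ref{Th:Kernel}.

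\subsection{Transversal Paving, Polynomial Version}\label{Subsec:Polynomials}

Throughout this subsection we keep the hypotheses of Theorem~\ref{Th:Transversal}. Let
\[
P=r^{-n}\sum_T\ovl{g_T},
\]
where $T$ runs over all transversals. The theorem is the combination of the next two propositions.

\begin{Prop}\label{Prop:Existence}
The polynomial $P$ is real rooted, and $\m(\ovl{g_T})\le\m(P)$ for some transversal $T$.
\end{Prop}

\begin{Prop}\label{Prop:RootBound}
We have $\m(P)\le2(\Lambda+s)/r$.
\end{Prop}

\subsubsection{Interlacing Families: Proof of Proposition~\ref{Prop:Existence}}

Let $\pi_i$ be a probability distribution on $V_i$. Form a random transversal $T$ by drawing independently from $\pi_1,\dots,\pi_n$. Then
\begin{equation}\label{Eq:Expected}
\mathbb E\,g_T=\prod_{i=1}^n\Big(\sum_{v\in V_i}\pi_i(v)\,\partial^{V_i\setminus\{v\}}\Big)g.
\end{equation}
The homogeneous polynomial $\sum_v\pi_i(v)z^{V_i\setminus\{v\}}=z^{V_i}\sum_v\pi_i(v)/z_v$ is real stable, because the last sum has negative imaginary part when all $z_v\in\Hh$. By Proposition~\ref{Prop:Closure}, the monic polynomial $\mathbb E\,\ovl{g_T}$ is real rooted for every choice of $\pi_1,\dots,\pi_n$.

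Start with the uniform distributions, for which $\mathbb E\,\ovl{g_T}=P$. By Proposition~\ref{Prop:Interlacing}, we can replace $\pi_1$ by a point mass without increasing the largest root. We then do the same with $\pi_2,\dots,\pi_n$ in turn. \qed

\subsubsection{The Barrier Method: Proof of Proposition~\ref{Prop:RootBound}}

Let $p_0(x_1,\dots,x_n)$ be obtained from $g$ by setting $z_v=x_i$ for all $v\in V_i$, and define
\[
p_j=\frac1{r!}\,\partial_j^{r-1}p_{j-1},\qquad j=1,\dots,n.
\]
On multi-affine polynomials, $(\sum_{v\in V_j}\partial_v)^{r-1}$ acts as $(r-1)!\sum_{v\in V_j}\partial^{V_j\setminus\{v\}}$. Hence $\ovl{p_n}=P$ by \eqref{Eq:Expected}. Each $p_j$ is real stable. It contains the monomial $x_1\cdots x_jx_{j+1}^r\cdots x_n^r$ with coefficient $1$, and all its other monomials divide this one.

When an index $j$ is fixed, we write a point of $\R^n$ as $(x',y)$, where $y$ is the $j$-th coordinate. The first lemma describes one application of $\partial_j^{r-1}$. It is a variant of the barrier step in \cite{LR,AB}, and as there, the smallest root enters the estimate.

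\begin{lemma}\label{Lem:Step}
Let $p$ be real stable of degree $r$ in $x_j$, and let $u\in\ab_p$. Then $y\mapsto p(u',y)$ has $r$ real roots $\lambda_1,\dots,\lambda_r$, all smaller than $u_j$. Put $q=\partial_j^{r-1}p/r!$. If
\begin{equation}\label{Eq:StepCondition}
r\theta-\sum_{k}\lambda_k\ \ge\ u_j-\min_k\lambda_k,
\end{equation}
then $(u',\theta)\in\ab_q$, and $\Phi_q^i(u',\theta)\le\Phi_p^i(u)$ for all $i\ne j$.
\end{lemma}

\begin{proof}
Let $c(x')=\partial_j^rp/r!$ be the leading coefficient of $p$ in $x_j$. By Lemma~\ref{Lem:Pick}, for $x'\ge u'$ we have $c(x')\ne0$ and
\[
p(x',y)=c(x')\prod_{k=1}^r\big(y-\lambda_k(x')\big),\qquad q(x',y)=c(x')\big(y-\ell(x')\big).
\]
Here the $\lambda_k(x')$ are real and smaller than $u_j$. Their mean $\ell(x')$ is a rational function with denominator $c(x')$.

Fix $x'\ge u'$ and $i\ne j$. Since $\partial_ip$ has degree at most $r$ in $x_j$, Lemma~\ref{Lem:Pick} gives
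\begin{equation}\label{Eq:Before}
\Phi_p^i(x',y)=\alpha+\sum_{k=1}^r\frac{w_k}{y-\lambda_k(x')},\qquad w_k\ge0.
\end{equation}
Multiply by $p(x',y)$ and apply $\partial_y^{r-1}/r!$. The result is $\partial_iq=\alpha q+c\sum_kw_k/r$, that is,
\begin{equation}\label{Eq:After}
\Phi_q^i(x',y)=\alpha+\sum_{k=1}^r\frac{w_k}{r\,(y-\ell(x'))}.
\end{equation}
We also have $\Phi_q^i=\partial_ic/c-\partial_i\ell/(y-\ell)$. Comparing residues gives $\partial_i\ell(x')=-\sum_kw_k/r\le0$. Therefore $\ell(x')\le\ell(u')$ for all $x'\ge u'$.

By \eqref{Eq:StepCondition}, $r(\theta-\ell(u'))\ge u_j-\lambda_k>0$ for every $k$. It follows that $q(x',y)\ne0$ when $x'\ge u'$ and $y\ge\theta$. It also follows that each term of \eqref{Eq:After} at $(u',\theta)$ is at most the corresponding term of \eqref{Eq:Before} at $(u',u_j)$.
\end{proof}

Next we bound the smallest root.

\begin{lemma}\label{Lem:Smallest}
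Let $j\in[n]$ and $u\in\ab_{p_{j-1}}$. Then all roots of $y\mapsto p_{j-1}(u',y)$ are at least $-\Lambda$.
\end{lemma}

\begin{proof}
Put $p=p_{j-1}$. For $\tau\ge0$, the polynomial $p(u'+\tau\1,\cdot)$ has $r$ real roots $\lambda_k(\tau)$. The smallest of them, $\lambda(\tau)$, is continuous in $\tau$. Regard $p$ as a polynomial in $x'$. The coefficient of its top monomial is $\ovl{g_{V_j}}(y)$, so the monic normalization of $p(u'+\tau\1,\cdot)$ converges to $\ovl{g_{V_j}}$ as $\tau\to\infty$. By Lemma~\ref{Lem:Monic}, $\lim_{\tau\to\infty}\lambda(\tau)\ge-\Lambda$.

Suppose that $\lambda(0)<y_0<-\Lambda$, and let $\tau_0$ be the largest solution of $\lambda(\tau)=y_0$. For $\tau>\tau_0$, all $\lambda_k(\tau)$ exceed $y_0$, and
\[
-\Phi_p^j(u'+\tau\1,y_0)=\sum_{k=1}^r\frac1{\lambda_k(\tau)-y_0}.
\]
By Lemma~\ref{Lem:Pick}, the left side is finite and non-decreasing on $(\tau_0,\infty)$. The right side tends to $+\infty$ as $\tau\downarrow\tau_0$. This is a contradiction.
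\end{proof}

The starting value of the barrier is estimated through a second moment, summed over a block. This is the source of the rate $1/r$.

\begin{lemma}\label{Lem:Start}
Let $b=\Lambda+s$. Then $b\1\in\ab_{p_0}$, and $\Phi_{p_0}^i(b\1)\le r/b+s/b^2$ for all $i\in[n]$.
\end{lemma}

\begin{proof}
The first claim follows from part 2 of Lemma~\ref{Lem:Monic}. For $y<b$ we have
\begin{equation}\label{Eq:Resolvent}
\frac1{b-y}=\frac1b+\frac y{b^2}+\frac{y^2}{b^2(b-y)}.
\end{equation}
On the support of $\mu_v$ we have $b-y\ge s$. So part 1 of Lemma~\ref{Lem:Monic} gives
\[
\Phi_{p_0}^i(b\1)=\sum_{v\in V_i}\int\frac{d\mu_v(y)}{b-y}\le\frac rb+\frac1{b^2s}\sum_{v\in V_i}\sigma_v^2(g)\le\frac rb+\frac s{b^2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop:RootBound}]
Put $b=\Lambda+s$ and $\theta=2b/r$. Let $u^{(j)}$ be the point whose first $j$ coordinates are $\theta$ and whose other coordinates are $b$. We show by induction on $j$ that
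\[
u^{(j)}\in\ab_{p_j}\qquad\text{and}\qquad\Phi_{p_j}^i(u^{(j)})\le\frac rb+\frac s{b^2}\quad\text{for all }i>j.
\]
The case $j=0$ is Lemma~\ref{Lem:Start}. Assume the claim for $j-1$. Put $u=u^{(j-1)}$, and let $\lambda_1,\dots,\lambda_r<b$ be the roots of $p_{j-1}(u',\cdot)$. By \eqref{Eq:Resolvent},
\[
\frac rb+\frac1{b^2}\sum_k\lambda_k\le\sum_k\frac1{b-\lambda_k}=\Phi_{p_{j-1}}^j(u)\le\frac rb+\frac s{b^2}.
\]
Thus $\sum_k\lambda_k\le s$. Together with Lemma~\ref{Lem:Smallest}, this gives
\[
r\theta-\sum_k\lambda_k\ge2b-s=b+\Lambda\ge b-\min_k\lambda_k.
\]
Lemma~\ref{Lem:Step} now yields the claim for $j$. For $j=n$ we obtain $\theta\1\in\ab_{p_n}$, so $P=\ovl{p_n}$ has no root in $[\theta,\infty)$.
\end{proof}

\subsection{Transversal Paving, Matrix Version}\label{Subsec:Matrices}

Let $V=V_1\sqcup\dots\sqcup V_n$ with $|V_i|=r$, and let $\Pi_i$ be the coordinate projection onto $V_i$. For a matrix $M$ indexed by $V$, put
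\[
\|M\|_{\bl}=\max\Big\{\|M\|,\ \max_i\|\Pi_iM\|_{\HS},\ \max_i\|M\Pi_i\|_{\HS}\Big\}.
\]
This is a norm, it is invariant under taking adjoints, and $\|M\|_{\bl}\le\sqrt r\,\|M\|$.

\begin{Cor}\label{Cor:Matrices}
Let $H_1,\dots,H_k$ be Hermitian matrices indexed by $V$, with zero diagonals. There is a transversal $T$ such that
\[
\forall l\in[k]\ :\ \|(H_l)_T\|\le\frac{7k}r\,\|H_l\|_{\bl}.
\]
\end{Cor}

\begin{proof}
We may assume that $\|H_l\|_{\bl}=1$ for all $l$. Let $g$ be the convolution of the $2k$ polynomials $\chi[\pm H_l]$. By Proposition~\ref{Prop:Convolution}, $g$ satisfies the hypotheses of Theorem~\ref{Th:Transversal} with $\Lambda=2k$ and $s=\sqrt{2k}$. So some transversal $T$ has $\m(\ovl{g_T})\le(4k+2\sqrt{2k})/r\le7k/r$. The polynomial $g_T$ is the convolution of the polynomials $\chi[\pm(H_l)_T]$. By part 2 of Proposition~\ref{Prop:Convolution}, every eigenvalue of each matrix $\pm(H_l)_T$ is at most $\m(\ovl{g_T})$.
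\end{proof}

\begin{proof}[Proof of Theorem~\ref{Th:Kernel}]
Let $V=[n]\times\Omega$ and $V_i=\{i\}\times\Omega$. A transversal is a set $T=\{(i,\omega_i):i\in[n]\}$, and
\[
(A\otimes W_l)_T=\big(A_{ij}W_l(\omega_i,\omega_j)\big)_{i,j}.
\]
The matrix $A\otimes W_l$ has zero diagonal. The rows and columns of $A$ have length at most $\|A\|$, and $\|W_l\|\le\|W_l\|_{\HS}$. Hence $\|A\otimes W_l\|_{\bl}\le\|A\|\|W_l\|_{\HS}$.

Let $J$ be the $n\times n$ matrix of ones, and put $H=(J-I_n)\otimes I_r$. Apply Corollary~\ref{Cor:Matrices}, with $k=2m+1$, to $H$ and to the matrices $\re(A\otimes W_l)$ and $\im(A\otimes W_l)$. The triangle inequality gives the stated bound.

Finally, suppose that $r\ge49k^2n$. Then $\|H\|_{\bl}=\sqrt{r(n-1)}$, so $\|H_T\|<7k\sqrt{n/r}\le1$. If $\omega_i=\omega_j$ for some $i\ne j$, then $H_T$ would have an entry equal to $1$. So the $\omega_i$ are distinct.
\end{proof}

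\section{Commutator Bounds}

\subsection{Commutators with a Diagonal Factor}\label{Subsec:Diagonal}

\begin{proof}[Proof of Theorem~\ref{Th:Diagonal}]
We begin with the upper bound. Let $q=\lceil21\sqrt n\,\rceil$ and
\[
\Omega=\big\{(a+\mathrm ib)/q:\ a,b\in\{0,\dots,q-1\}\big\},\qquad r=|\Omega|=q^2\ge441n.
\]
Put $W(\omega,\omega')=1/(\omega-\omega')$ for $\omega\ne\omega'$, and $W(\omega,\omega)=0$. There are $8j$ points of $\Z^2$ with sup norm $j\ge1$. Therefore,
\[
\frac{\|W\|_{\HS}^2}{r^2}\le\frac{q^2}r\sum_{j=1}^{q-1}\frac{8j}{j^2}\le8\big(1+\log(21\sqrt n)\big)\le4(9+\log n).
\]
Let $A$ have zero diagonal. Theorem~\ref{Th:Kernel}, with $m=1$, gives distinct $\omega_1,\dots,\omega_n\in\Omega$ such that $C=(A_{ij}W(\omega_i,\omega_j))_{i,j}$ satisfies $\|C\|\le84\sqrt{9+\log n}\,\|A\|$. Let $B$ be the diagonal matrix with entries $\omega_i-(1+\mathrm i)/2$. Then $[B,C]_{ij}=(\omega_i-\omega_j)C_{ij}=A_{ij}$ and $\|B\|\le1/\sqrt2$. Since $84/\sqrt2<60$, the upper bound follows.

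For the lower bound, take the unitary Fourier matrix, replace its diagonal by zeros and divide by $2$. The resulting matrix $A$ has $\|A\|\le1$ and $|A_{ij}|^2=1/(4n)$ for $i\ne j$. Suppose that $A=[B,C]$ with $B=\Diag(b_1,\dots,b_n)$ and $\|B\|=1$. Then the $b_i$ are distinct and
\[
\|C\|^2\ge\frac1n\|C\|_{\HS}^2\ge\frac1{4n^2}\sum_{i\ne j}\frac1{|b_i-b_j|^2}.
\]
For $k\ge0$, partition $[-1,1]^2$ into $4^k$ equal squares. Let $N_k$ be the number of ordered pairs $i\ne j$ for which $b_i$ and $b_j$ lie in the same square. By the Cauchy-Schwarz inequality, $N_k\ge n^24^{-k}-n$. So $4^kN_k\ge n^2/2$ whenever $4^k\le n/2$, and for $n\ge2$ there are at least $\frac23\log_4n$ such $k$. A pair at distance $\delta$ is counted in $N_k$ only if $4^k\le8/\delta^2$, so it contributes at most $32/(3\delta^2)$ to $\sum_k4^kN_k$. Hence
\[
\|C\|^2\ge\frac1{4n^2}\cdot\frac3{32}\cdot\frac{n^2}2\cdot\frac23\log_4n=\frac{\log_4n}{128}\ge\frac{\log n}{14^2}.\qedhere
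\]
\end{proof}

The logarithm appears because $|x|^{-2}$ is not locally integrable in the plane. In three dimensions it is, and this has the following consequence.

\begin{Cor}\label{Cor:Two}
Every bounded operator $A$ on $\ell^2(\N)$ with zero diagonal can be written as $[B_1,C_1]+[B_2,C_2]$, where all four operators are bounded and $B_1,B_2$ are diagonal. In general, one such commutator is not enough.
\end{Cor}

\begin{proof}
First let $A$ be an $n\times n$ matrix. Take $\Omega=\{0,1/q,\dots,(q-1)/q\}^3$, viewed as a subset of $\C\times\R$, with $r=q^3\ge1225n$. For $\omega-\omega'=(\zeta,\xi)\ne0$, put
\[
W_1(\omega,\omega')=\frac{\bar\zeta}{|\zeta|^2+\xi^2},\qquad W_2(\omega,\omega')=\frac{\xi}{|\zeta|^2+\xi^2},
\]
and let both kernels vanish on the diagonal. At most $26j^2$ points of $\Z^3$ have sup norm $j\ge1$, so $\|W_l\|_{\HS}^2\le26r^2$. Take the distinct points $\omega_i=(\zeta_i,\xi_i)$ given by Theorem~\ref{Th:Kernel} with $m=2$. Put $B_1=\Diag(\zeta_i)$, $B_2=\Diag(\xi_i)$ and $C_l=(A_{ij}W_l(\omega_i,\omega_j))_{i,j}$. Then
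\[
A_{ij}=(\zeta_i-\zeta_j)(C_1)_{ij}+(\xi_i-\xi_j)(C_2)_{ij},\qquad\|B_l\|\le\sqrt2,\quad\|C_l\|\le70\sqrt{26}\,\|A\|.
\]
For an operator on $\ell^2(\N)$, apply this to its upper left corners, and pass to a subsequence along which all matrix entries converge. The identities and the norm bounds hold in the limit.

For the last claim, take the direct sum over $n$ of the matrices used in the lower bound of Theorem~\ref{Th:Diagonal}. If it were $[B,C]$ with $B$ diagonal, compressing to the $n$-th summand would give $\|B\|\|C\|\ge\sqrt{\log n}/14$ for every $n$.
\end{proof}

\subsection{Commutators with a Normal Factor}\label{Subsec:Normal}

We use the recursive scheme of \cite{JOS}, in which each diagonal block of $A$ receives its own small square in the plane. A block of norm $\varepsilon\|A\|$ needs a square with side of order $\varepsilon$. So the recursion closes if the squares of the block norms have a small sum. Paving in a fixed basis only makes this sum bounded. We will make it small by changing the basis.

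The following lemma is the form of the scheme that we need. Its proof is in Appendix~\ref{App:Gluing}. Let $Q=[0,1]+\mathrm i[0,1]$.

\begin{lemma}\label{Lem:Gluing}
Let $\C^n=E_1\oplus\dots\oplus E_N$ be an orthogonal decomposition, and let $A_j$ be the compression of $A\in\Mcal_n(\C)$ to $E_j$. Let $\varepsilon_1,\dots,\varepsilon_N\ge\eta>0$ satisfy $\sum_j\varepsilon_j^2\le1/64$. Suppose that $A_j=[B_j,C_j]$, where $B_j$ is normal with spectrum in $Q$ and $\|C_j\|\le L\varepsilon_j$. Then $A=[B,C]$, where $B$ is normal with spectrum in $Q$ and
\[
\|C\|\le\frac L2+\frac N{2\eta}\,\|A\|.
\]
\end{lemma}

We also need two classical results. The second is the Steinitz lemma.

\begin{Th}[\cite{Fil}]\label{Th:Fillmore}
Every complex square matrix is unitarily similar to a matrix whose diagonal entries are all equal.
\end{Th}

\begin{Th}[\cite{GS}]\label{Th:Steinitz}
Finitely many vectors in the unit ball of a $d$-dimensional real normed space, with sum zero, can be ordered so that all partial sums have norm at most $d$.
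\end{Th}

The next proposition is the main step. We choose a basis in which every transversal has trace zero and reduces the real part at the rate $1/r$. The choice of the transversals is then still available for the imaginary part.

\begin{Prop}\label{Prop:Splitting}
Let $r\ge1$ be an integer and let $\alpha,\beta>0$. Let $A\in\Mcal_n(\C)$ have trace zero, with $\|\re A\|\le\alpha$ and $\|\im A\|\le\beta$. Then $\C^n$ is the orthogonal sum of fewer than $r$ lines, to each of which $A$ compresses to zero, and of subspaces $E_1,\dots,E_r$ of dimension $\lfloor n/r\rfloor$, such that the compression $A_t$ of $A$ to $E_t$ satisfies
\[
\tr A_t=0,\qquad\|\re A_t\|\le\frac{4\alpha}r,\qquad\|\im A_t\|\le\frac{18\beta}{\sqrt t}.
\]
\end{Prop}

\begin{proof}
By Theorem~\ref{Th:Fillmore}, $A$ has zero diagonal in some orthonormal basis. Split off $n-r\lfloor n/r\rfloor$ of the basis vectors as lines. The compression to the span of the others still satisfies the hypotheses. So we may assume that $n$ is a positive multiple of $r$.

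Put $X=\re A$ and $Y=\im A$, and pass to an orthonormal eigenbasis of $X$. The vectors $(X_{vv}/\alpha,Y_{vv}/\beta)$ lie in $[-1,1]^2$ and have sum zero. By Theorem~\ref{Th:Steinitz}, we can order the basis so that their partial sums lie in $[-2,2]^2$. Cut the ordered basis into consecutive blocks $V_1,\dots,V_{n/r}$ of size $r$. Then $|\tr X_{V_i}|\le4\alpha$ and $|\tr Y_{V_i}|\le4\beta$.

Now use Theorem~\ref{Th:Fillmore} to change the basis inside each block, so that $A_{V_i}$ has constant diagonal. In the new basis $X$ is block diagonal, and for $v\in V_i$,
\[
A_{vv}=\frac1r\tr A_{V_i},\qquad|X_{vv}|\le\frac{4\alpha}r,\qquad|Y_{vv}|\le\frac{4\beta}r.
\]
Consequently, for every transversal $T$ we have $\tr A_T=\frac1r\tr A=0$, and $X_T$ is a diagonal matrix of norm at most $4\alpha/r$.

Let $H$ be the off-diagonal part of $Y$, so that $\|H\|\le2\beta$. We choose disjoint transversals $T_r,T_{r-1},\dots,T_1$, in this order. When $T_t$ is to be chosen, each block has $t$ unused elements. With respect to these smaller blocks, the submatrix $H'$ of $H$ on the unused elements has $\|H'\|_{\bl}\le2\beta\sqrt t$. Corollary~\ref{Cor:Matrices}, with $k=1$ and block size $t$, provides $T_t$ with $\|H_{T_t}\|\le14\beta/\sqrt t$. Hence
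\[
\|Y_{T_t}\|\le\frac{4\beta}r+\frac{14\beta}{\sqrt t}\le\frac{18\beta}{\sqrt t}.
\]
Take $E_t$ to be the span of the basis vectors in $T_t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Th:Normal}]
Fix $r=2^{25}$ and $K=2r^4$. We show by induction on $n$ that every $A\in\Mcal_n(\C)$ of trace zero equals $[B,C]$, where $B$ is normal with spectrum in $Q$ and $\|C\|\le K\|A\|$. The theorem follows by subtracting $\frac{1+\mathrm i}2I$ from $B$. The case $A=0$, which includes $n=1$, is trivial. So assume that $n\ge2$ and $\|A\|=1$.

Apply Proposition~\ref{Prop:Splitting} to $A$ with $\alpha=\beta=1$. Multiplication by $\mathrm i$ exchanges the real and imaginary parts up to sign. We can therefore apply the proposition again, to each $\mathrm iA_t$, with $\alpha=18/\sqrt t$ and $\beta=4/r$. This decomposes $\C^n$ into fewer than $r^2$ lines with zero compression, and $r^2$ subspaces $E_{t,t'}$. The compression $A_{t,t'}$ of $A$ to $E_{t,t'}$ has trace zero, and
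\[
\|A_{t,t'}\|\le\varepsilon_{t,t'}:=\frac{72}r\Big(\frac1{\sqrt t}+\frac1{\sqrt{t'}}\Big).
\]
Subspaces of dimension zero are discarded. Assign to each line the number $\eta=r^{-2}$, and note that $\varepsilon_{t,t'}\ge\eta$. The sum of the squares of all the assigned numbers is at most
\[
\frac{2\cdot72^2}{r^2}\sum_{t,t'=1}^r\Big(\frac1t+\frac1{t'}\Big)+\frac1{r^2}\le\frac{20736\,(1+\log r)}r+\frac1{r^2}<0.012<\frac1{64}.
\]
Every subspace in the decomposition has dimension less than $n$. By the induction hypothesis, Lemma~\ref{Lem:Gluing} applies with $L=K$ and $N\le2r^2$. It gives $A=[B,C]$ with $B$ as required and $\|C\|\le K/2+r^4=K$.
\end{proof}

We have made no attempt to optimize $K$. The proof uses that the spectrum of $B$ can spread over a two-dimensional set, so it leaves the following question unanswered.

\begin{Pro}
Does Theorem~\ref{Th:Normal} remain true if $B$ is required to be Hermitian?
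\end{Pro}

\appendix

\section{Appendix: Proof of Lemma~\ref{Lem:Gluing}}\label{App:Gluing}

Let $w_j$ be the integer power of $2$ with $4\varepsilon_j\le w_j<8\varepsilon_j$. Then $\sum_jw_j^2<1$. We first place axis-parallel squares $Q_j$ of side $w_j$ inside $Q$, with disjoint interiors. We do this in order of decreasing size. When $Q_j$ is to be placed, the squares already placed form a union of cells of the grid of mesh $w_j$. Their total area is less than $1$, so some cell is free, and we take it as $Q_j$.

Let $Q_j'=c_j+\frac{w_j}2Q$ be the square with the same center as $Q_j$ and half its side. Put
\[
B_j'=c_jI+\frac{w_j}2B_j,\qquad C_j'=\frac2{w_j}C_j.
\]
Then $B_j'$ is normal with spectrum in $Q_j'$, $[B_j',C_j']=A_j$ and $\|C_j'\|\le L/2$. Let $B=\bigoplus_jB_j'$.

For $j\ne l$, let $A_{jl}\colon E_l\to E_j$ be the corresponding block of $A$. We need to solve
\begin{equation}\label{Eq:Sylvester}
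B_j'C_{jl}-C_{jl}B_l'=A_{jl}.
\end{equation}
The squares $Q_j$ and $Q_l$ are separated by a horizontal or a vertical line. So $Q_j'$ and $Q_l'$ are separated by a strip of width $(w_j+w_l)/4\ge2\eta$. Hence there are $\zeta\in\{\pm1,\pm\mathrm i\}$ and $a\in\R$ such that the spectrum of $R=\zeta B_j'-aI$ lies in $\{\re z\ge2\eta\}$ and the spectrum of $S=\zeta B_l'-aI$ lies in $\{\re z\le0\}$. These matrices are normal, so $\|e^{-tR}\|\le e^{-2\eta t}$ and $\|e^{tS}\|\le1$ for $t\ge0$. Define
\[
C_{jl}=\zeta\int_0^\infty e^{-tR}A_{jl}\,e^{tS}\,dt.
\]
Integrating the derivative of the integrand gives $RC_{jl}-C_{jl}S=\zeta A_{jl}$, which is \eqref{Eq:Sylvester}. Moreover, $\|C_{jl}\|\le\|A\|/(2\eta)$.

Let $C$ have diagonal blocks $C_j'$ and off-diagonal blocks $C_{jl}$. Then $[B,C]=A$. The block diagonal part of $C$ has norm at most $L/2$, and the remaining part has norm at most $N\max_{j\ne l}\|C_{jl}\|\le N\|A\|/(2\eta)$. \qed

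\end{document}
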